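\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cF{\mathcal F}
\def\dd{{\rm d}}
\def\1{\mathbf 1}

\title[Finite-mode control of arbitrary processes]{Finite-mode control of arbitrary processes: A quasi-polynomial simulation algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies stochastic control problems in which an arbitrary uncontrolled process drives the costs and the transitions of a controlled variable with $K$ values. Optimal stopping, multiple stopping and optimal switching are of this form. The model is accessible only through a simulator. We prove that, for every fixed $K$, the value and the decisions of a near-optimal strategy can be computed to accuracy $\varepsilon$ over $T$ periods with $\exp(O(\log^{4K+1}(T/\varepsilon)))$ operations. The bound is independent of the uncontrolled state space. It requires no regularity, no function approximation and no limit on the number of switches. Earlier bounds of this generality are exponential in $T$. The algorithm is a policy iteration in which deviations from a reference path are priced by multiplicative updates, and the best deviation solves a problem with $K-1$ modes. We also show that every algorithm needs $\exp(\Omega(\min\{T,K\log(1/\varepsilon)\}))$ samples, so the exponent has to grow with $K$.
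\end{abstract}
\maketitle

\smallskip
\noindent\textbf{AMS subject classification}: 93E20, 60G40, 65C05, 68Q25, 90C40.

\section{Introduction}

In many stochastic control problems the state has two very different parts. One is large and cannot be influenced, such as a vector of prices or the whole history of a signal. The other is controlled and small: an option is alive or exercised, a plant runs in one of a few regimes, a contract has a few rights left. We call the second part the \emph{mode}.

Dianetti, Ferrari and Xu \cite{DFX} develop a reinforcement learning (RL) approach to the simplest problem of this kind, the optimal stopping (OS) of a diffusion in $\R^d$. They regularize the problem by an entropy term, prove a policy improvement theorem, and give numerical evidence that their model-free algorithm scales with $d$. A basic question lies behind this and much related work. \emph{If only a small part of the state is controlled, can the problem be solved from simulations at a cost that is exponential neither in the dimension nor in the horizon?}

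Classical methods pay one of these two prices. Grids, and regression without prior knowledge of a good basis, have worst-case cost exponential in the dimension. Nested simulation ignores the dimension but has cost exponential in the number $T$ of periods, which is unavoidable for general Markov decision processes \cite{KMN}. For OS, Chen and Goldberg \cite{CG} obtain the dimension-free cost $\exp(O(\varepsilon^{-2}))T^{O(1/\varepsilon)}$, by an expansion that relies on there being a single irreversible decision.

We answer the question positively for any fixed number of modes, with a controller who may change mode in every period. We answer it negatively when the number of modes is comparable to the horizon.

\subsection{This work and its contributions}
The results are described informally here and stated precisely in Section \ref{sec:problem}. We consider
\[
V:=\inf_{(a_t)}\E\Big[\sum_{t=0}^{T-1}c_t(i_t,a_t)\Big],\qquad\text{subject to}\quad i_{t+1}=f_t(i_t,a_t).
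\]
The mode $i_t$ takes $K$ values, and the problem may also terminate. The random tables $c_t$ and $f_t$ are generated by an uncontrolled Markov chain $X$ on any measurable space. Let $n$ bound the horizon, the number of actions, the costs and $1/\varepsilon$. We show the following.
\begin{itemize}
\item \textbf{Upper bound} (Theorem \ref{thm:upper}). The value, and each decision of an $\varepsilon$-optimal strategy, can be computed with $\exp(C_K\log^{4K+1}n)$ operations.
\item \textbf{Lower bound} (Theorem \ref{thm:lower}). Every algorithm needs $\exp(\Omega(\min\{T,K\log(1/\varepsilon)\}))$ simulator calls.
\item \textbf{Continuous time} (Theorem \ref{thm:diffusion}). Optimal switching and stopping of a Lipschitz diffusion in $\R^d$ can be solved at a cost polynomial in $d$ and quasi-polynomial in $1/\varepsilon$. The bound is uniform as the switching costs tend to zero.
\end{itemize}

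The upper bound is proved by induction on $K$. Fix a strategy and regard its mode process as a \emph{reference path}. Any other strategy differs from it by a sequence of excursions, and during an excursion only $K-1$ modes are available. The best single excursion can therefore be computed by induction. The difficulty is that taking one excursion forecloses others, so that a greedy improvement may gain very little.

We resolve this by charging an adapted price $q_t$ for being away from the reference path at time $t$. We run the greedy strategy and raise the price by a constant factor wherever that strategy is away. If a profitable excursion starts at time $t$, then the greedy strategy either takes it or is already away. In both cases $q_t$ rises. Thus all profitable excursions disappear after $O(\log n)$ rounds, simultaneously at all times and on all paths of $X$. This yields a policy iteration that converges in polylogarithmically many steps, provided the reference path never terminates. A scaling argument then removes that proviso.

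The result concerns complexity, and the algorithm is not meant for practical use. The upper bound is quasi-polynomial. We do not prove that a polynomial bound holds for every fixed $K$.

\subsection{Related literature}
The paper touches on three lines of research.

\smallskip\noindent\textbf{RL for optimal stopping.}
The policy iteration of \cite{DFX} is shown there to improve the value at each step. Convergence of a related scheme is proved in \cite{DFX2} for a one-dimensional real option model. A model-free method based on the stochastic maximum principle is developed in \cite{BHW}. In \cite[Section 3.2]{DFX} the entropy term acts as a family of constant running subsidies or charges for not stopping. Our prices play a similar role, but they are adapted processes tuned by the algorithm.

\smallskip\noindent\textbf{Complexity of simulation methods.}
The closest works are \cite{KMN} and \cite{CG}, described above. Fixed-accuracy schemes for problems with a bounded number of changes of action are studied in \cite{Chen}. The weighted mesh method of \cite{BKS} solves continuous-time OS at a cost of order $C^d\varepsilon^{-2d-14}$, up to logarithms. Regression methods for switching are analyzed in \cite{ACLP,CL}. Multilevel estimators of nested expectations nearly attain the rate $\varepsilon^{-2}$ for a fixed horizon, with constants at least exponential in that horizon \cite{SW}. Decision processes with exogenous inputs are approached through hindsight optimization in \cite{Sinclair}. To the best of our knowledge, no dimension-free bound subexponential in $T$ was known for the class considered here.

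\smallskip\noindent\textbf{Packing, scaling and secret sharing.}
Choosing non-overlapping excursions is a packing problem. Multiplicative price updates for packing problems are classical \cite{GK,LN}, and they are combined with blocking flows in \cite{AKR}. Repeatedly subtracting a potential from nonnegative costs is the scaling technique of \cite{Gabow}; in stochastic control it is related to the penalties of \cite{BSS}. What is added here is the reduction from $K$ to $K-1$ modes, the treatment of termination, and an adapted implementation whose cost does not depend on the size of the scenario tree. The hard instance combines the sum-check protocol \cite{LFKN} with recursive secret sharing \cite{Shamir}.

\subsection{Outline of the paper}
Section \ref{sec:problem} introduces the model and states the main results. Section \ref{sec:prices} develops the pricing procedure, and Section \ref{sec:upper} uses it to prove the upper bound. The lower bound is proved in Section \ref{sec:lower}. Appendix \ref{app} treats the continuous-time problem.

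\subsection{General notation}
We write $[K]=\{1,\dots,K\}$ and $z^+=\max\{z,0\}$, and $\log$ is the natural logarithm. The sum $\sum_t$ runs over $t=0,\dots,T-1$. The letter $C$ denotes constants that may change from line to line and, unless stated otherwise, depend only on $K$. Relations between random variables hold almost surely.

\section{The control problem and its simulation complexity}\label{sec:problem}

Let $E$ be a measurable space, $A$ a finite set of actions, and $\dagger$ an extra mode that represents termination. For $t<T$, let $P_t$ be a probability kernel from $E$ to
\[
E\times[-B,B]^{[K]\times A}\times([K]\cup\{\dagger\})^{[K]\times A}.
\]
Given the past, the triple $(X_{t+1},c_t,f_t)$ has law $P_t(X_t,\cdot)$. It is revealed at time $t+1$. A filtration $(\cF_t)$ is \emph{admissible} if it contains the history of these triples and the conditional law of the next triple given $\cF_t$ is still $P_t(X_t,\cdot)$. We write $\E_t=\E[\,\cdot\,|\cF_t]$.

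A \emph{strategy} is an $A$-valued process $(a_t)$ adapted to an admissible filtration. In mode $i_t\in[K]$ it pays $c_t(i_t,a_t)$ and moves to $i_{t+1}=f_t(i_t,a_t)$. We set $c_t(\dagger,a)=0$ and $f_t(\dagger,a)=\dagger$. These data define a \emph{$K$-mode problem}. It is \emph{conservative} if $f_t$ maps $[K]\times A$ into $[K]$.

The minimal expected cost is given by $V_T=0$, $V_t(x,\dagger)=0$ and
\begin{equation}\label{eq:bellman}
V_t(x,i)=\min_{a\in A}Q_t(x,i,a),\qquad Q_t(x,i,a)=\E\big[c_t(i,a)+V_{t+1}(X_{t+1},f_t(i,a))\,\big|\,X_t=x\big].
\end{equation}
We abbreviate $V_t(X_t,i)$ to $V_t(i)$, and likewise for $Q$. By telescoping, every strategy satisfies
\begin{equation}\label{eq:regret}
\E_0\sum_tc_t(i_t,a_t)-V_0(i_0)=\E_0\sum_t\big(Q_t(i_t,a_t)-V_t(i_t)\big).
\end{equation}
In particular, the value is the same for all admissible filtrations.

\begin{remark}
OS is the case $K=1$, and multiple stopping with $K$ rights has $K$ modes. Optimal switching is the case $A=[K]$ and $f_t(i,a)=a$, with arbitrary random running and switching costs. The transitions may also be random and depend on $X$, as for a small inventory facing correlated demand. Since $X_t$ may be an entire path, the Markov property is no restriction.
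\end{remark}

\begin{assumption}\label{ass:sim}
The algorithm knows $K$, $A$, $T$ and $B$. It can call a simulator which, given $(t,x)$, returns an independent sample from $P_t(x,\cdot)$.
\end{assumption}

An \emph{operation} is a simulator call, an arithmetic operation or comparison of real numbers, or the storage or retrieval of a number or a state. Our algorithm never inspects a state. It only passes states back to the simulator.

\begin{theorem}\label{thm:upper}
For every $K\ge1$ there are a constant $C_K$ and an algorithm with the following properties. Consider a $K$-mode problem under Assumption \ref{ass:sim}, let $\varepsilon>0$, and let $n\ge\max\{2,T,|A|,B,1/\varepsilon\}$.
\begin{enumerate}
\item Given $(t,x,i)$, the algorithm returns $\widehat V$ with $\P(|\widehat V-V_t(x,i)|\le\varepsilon)\ge3/4$, using at most
\begin{equation}\label{eq:bound}
\exp\big(C_K\log^{4K+1}n\big)
\end{equation}
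operations.
\item It implements a strategy whose expected cost is at most $V_0(x,i)+\varepsilon$ for every initial condition $(x,i)$. Each action is computed from $(t,X_t,i_t)$ within the bound \eqref{eq:bound}.
\end{enumerate}
\end{theorem}

The next result shows that no such bound can hold uniformly in $K$.

\begin{theorem}\label{thm:lower}
Let $K\ge2$, $T\ge1$ and $0<\varepsilon<1/3$. Suppose that an algorithm estimates $V_0(x,i)$ within $\varepsilon$, with probability at least $3/4$, for every conservative $K$-mode problem with horizon $T$, $K$ actions and total cost in $[0,1]$. Then its worst-case number of simulator calls is at least
\[
2^{\min\{T,\ \lfloor\frac{K-1}{2}\log\frac1{3\varepsilon}\rfloor\}}.
\]
\end{theorem}

For $K=T$ and $\varepsilon=1/10$, for example, the cost is exponential in $T$, although the controlled part of the problem has only polynomial size.

\subsection{Switching and stopping of diffusions}
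Let $W$ be a $d$-dimensional Brownian motion, let $\rho>0$, and consider
\[
\dd X_t=b(X_t)\,\dd t+\sigma(X_t)\,\dd W_t,\qquad X_0=x\in\R^d.
\]
A control consists of a stopping time $\tau$ and an adapted c\`adl\`ag process $I$ with values in $[K]$ and $I_{0-}=i$. Both may use randomization independent of $W$. Define
\begin{equation}\label{eq:switching}
U(x,i):=\sup_{I,\tau}\E\Big[\int_0^\tau e^{-\rho t}\pi_{I_t}(X_t)\,\dd t-\sum_{0\le t\le\tau}e^{-\rho t}\kappa(I_{t-},I_t)+e^{-\rho\tau}G(X_\tau)\Big],
\end{equation}
where the last term is zero if $\tau=\infty$.

\begin{assumption}\label{ass:diff}
There are $L>0$ and $M\ge2$ such that:
\begin{enumerate}
\item $b$ and $\sigma$ are $L$-Lipschitz in the Euclidean and Frobenius norms, and $|x|+|b(0)|+|\sigma(0)|\le M$;
\item $\pi_1,\dots,\pi_K$ and $G$ are $M$-Lipschitz and bounded by $M$;
\item $\kappa:[K]^2\to[0,M]$ vanishes on the diagonal and satisfies the triangle inequality.
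\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:diffusion}
Under Assumption \ref{ass:diff}, let $\varepsilon\in(0,1]$. One can estimate $U(x,i)$ within $\varepsilon$ with probability at least $3/4$, and implement an $\varepsilon$-optimal control, using at most
\[
d^2\exp\big(C\log^{4K+1}(M/\varepsilon)\big)
\]
arithmetic operations, Gaussian samples and evaluations of $b,\sigma,\pi_j,G$. Here $C$ depends only on $K$, $L$ and $\rho$.
\end{theorem}

No ellipticity is assumed, and the switching costs may be arbitrarily small or zero. For $K=1$, \eqref{eq:switching} is the OS problem of \cite{DFX} with bounded rewards.

\section{Pricing deviations from a reference path}\label{sec:prices}

Throughout Sections \ref{sec:prices} and \ref{sec:upper} we take the initial time to be $0$. A \emph{solver} for a class of problems is an algorithm that estimates the value within $1/n$, with probability at least $3/4$, whenever $n\ge\max\{2,T,|A|,B\}$. It has \emph{order $p$} if it uses at most $\exp(C\log^pn)$ operations.

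\subsection{Layers}
We shall construct many auxiliary adapted processes by simulation. To keep track of their cost, we add them to the state in layers.

A \emph{layer} attaches a list of numbers to each time $t$. The list is computed from the history up to $t$, including all lists attached so far, by at most $n^C$ operations and \emph{estimates}. An estimate asks, with a tolerance of at least $n^{-C}$, for one of the following:
\begin{enumerate}
\item[(E1)] the conditional expectation at time $t$ of a random variable bounded by $n^C$;
\item[(E2)] the value at the current state of a control problem for which a solver is available, and whose horizon, number of actions and costs are at most $n^C$.
\end{enumerate}
These quantities must be defined on the chain as it was before the layer was added. One sample of the random variable, or one simulator call for the control problem, must be obtainable from $n^C$ operations and steps of that chain. Every estimate uses fresh simulations.

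The history together with its lists is the state of a new Markov chain. We simulate one step of it by simulating one step of the previous chain and then computing the new list. Given the history, the simulations behind an estimate are independent of the actual future. Hence the new filtration is admissible for the previous chain, and \emph{adding a layer changes none of the conditional expectations or values defined before}. We can therefore use a single symbol $\E_t$ for conditioning on everything attached up to time $t$.

The next lemma allows us to reason as if estimates never failed.

\begin{lemma}\label{lem:layers}
Consider a construction with $m$ layers whose result is a number attached to time $0$. Suppose that the result is correct whenever all estimates are almost surely within their tolerances. Suppose that each solver call in layer $r$ uses at most $w_r\ge1$ operations, and that
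\[
\sum_{r=1}^m(\log n+\log w_r)\le C\log^pn.
\]
Then a correct result can be computed with probability at least $3/4$, using at most $\exp(C'\log^pn)$ operations, where $C'$ does not depend on $n$.
\end{lemma}

\begin{proof}
An estimate of type (E1) is obtained with probability $3/4$ by averaging $n^C$ samples, and one of type (E2) by a call to the solver. Repeat each estimate an odd number $\nu$ of times and take the median. By Hoeffding's inequality, it then fails with probability at most $e^{-\nu/8}$.

Define an \emph{ideal} construction, layer by layer, by projecting each median onto the tolerance interval around the true quantity for the preceding ideal chain. Its result is correct. Layer $r$ multiplies the cost of one step by at most $n^Cw_r\nu^2$. So the whole computation, including all nested calls, involves at most
\[
Z:=\prod_{r=1}^m n^Cw_r\nu^2
\]
operations and medians.

The actual algorithm omits the projections and halts after $Z$ operations. Run both with the same randomness. They agree until a projection first changes a median. In the ideal run, each median is computed from independent samples of the appropriate ideal chain, so such a change occurs with probability at most $Ze^{-\nu/8}$. Take $\nu$ to be an odd integer close to a large constant multiple of $n$. Then $\log Z\le C'\log^pn$ and $Ze^{-\nu/8}\le1/4$.
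\end{proof}

From now on all estimates are within their tolerances. We say that the costs are \emph{known} if $c_t$ is part of the state at time $t$. One layer reduces any problem to this case: replacing $c_t$ by an estimate of $\E_tc_t$ with tolerance $\delta$ changes all values by at most $T\delta$.

\subsection{Reference paths and prices}
In the rest of this section the costs are known and bounded by $B$. We set $D:=2TB$ and fix $\delta\in(0,D/2]$.

An adapted process $H_t(i)$ with $H_T=0$ and $H_t(\dagger)=0$ is a \emph{$\gamma$-subsolution} if
\begin{equation}\label{eq:sub}
H_t(i)\le c_t(i,a)+\E_tH_{t+1}(f_t(i,a))+\gamma\qquad\text{for all }t<T,\ i\in[K],\ a\in A.
\end{equation}
By backward induction, such a process satisfies $H\le V+T\gamma$.

A \emph{reference path} is a pair of processes $(\ell_t,k_t)$ attached to the state, with $\ell_t\in[K]$ and $|k_t|\le B$, such that
\begin{equation}\label{eq:slack}
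p_t:=k_t+\E_tV_{t+1}(\ell_{t+1})-V_t(\ell_t)\ge0.
\end{equation}
The modes and costs of a strategy that never terminates form a reference path, by \eqref{eq:bellman}. We always have $p_t\le D$. The cost and the optimality gap of the path are
\[
J:=\E_0\sum_tk_t,\qquad\Gamma:=J-V_0(\ell_0)=\E_0\sum_tp_t.
\]

A \emph{price} is a process $q_t\in(0,2D]$ attached to the state. Given a price, define $H=H[q]$ by $H_T=0$, $H_t(\dagger)=0$ and
\begin{equation}\label{eq:H}
H_t(\ell_t):=\E_t\sum_{s=t}^{T-1}(k_s-q_s),\qquad H_t(i):=\min_aS_t(i,a)\quad\text{for }i\in[K]\setminus\{\ell_t\},
\end{equation}
where $S_t(i,a):=c_t(i,a)+\E_tH_{t+1}(f_t(i,a))$. The profit of the best excursion starting at time $t$ is
\[
g_t=g_t[q]:=H_t(\ell_t)-\min_aS_t(\ell_t,a).
\]

\begin{lemma}\label{lem:H}
The following statements hold.
\begin{enumerate}
\item If $g_t\le\gamma$ for all $t$, where $\gamma\ge0$, then $H$ is a $\gamma$-subsolution.
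\item We have $g_t[q]\le D-q_t$. If $q\le q'$ at all times, then $g_t[q']\le g_t[q]$.
\item Estimates of $H$, $S$ and $g$ with tolerance $\delta$ can be attached by two layers that call only a solver for $(K-1)$-mode problems.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from the definitions.

For the second, consider a strategy started at $(t,\ell_t)$. Let $\sigma$ be the first time $s>t$ with $i_s=\ell_s$, and let $\sigma=T$ if there is none. Dynamic programming in \eqref{eq:H} shows that $\min_aS_t(\ell_t,a)$ is the infimum of $\E_t[\sum_{s=t}^{\sigma-1}c_s(i_s,a_s)+H_\sigma(\ell_\sigma)]$ over such strategies. Therefore
\[
g_t[q]=\sup\ \E_t\sum_{s=t}^{\sigma-1}\big(k_s-c_s(i_s,a_s)-q_s\big).
\]
The set of strategies does not depend on $q$, and $\sigma>t$. This gives the second claim.

For the third, label the modes other than $\ell_t$ by $1,\dots,K-1$ in increasing order. Treat a transition to $\ell_{t+1}$ as termination, with the extra cost $\sum_{s>t}(k_s-q_s)$ evaluated along an independent continuation from time $t+1$. This extra cost has conditional mean $H_{t+1}(\ell_{t+1})$. We obtain a $(K-1)$-mode problem with value $H_t(i)$, $i\ne\ell_t$. Its costs are bounded by $B+T(B+2D)$, and its simulator uses at most $T$ steps of the chain. The remaining value $H_t(\ell_t)$ is of type (E1). The first layer attaches estimates $\widehat H$ with tolerance $\delta/3$. The second estimates $\E_t\widehat H_{t+1}(f_t(i,a))$ with the same tolerance.
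\end{proof}

\subsection{The pricing procedure}
Fix $\eta\in(0,1]$. Algorithm \ref{alg} describes one \emph{round}. It builds a new path $(\tilde\ell,\tilde k)$, an indicator $\chi_t$ of being away from the reference path, and a new price. All three are computed forward in time, so a round consists of a bounded number of layers.

\begin{algorithm}[ht]
\caption{One round, given a reference path $(\ell,k)$ and a price $q$}\label{alg}
\begin{algorithmic}[1]
\State Attach estimates $\widehat S$, $\widehat g$ for the price $q$, with tolerance $\delta$. Set $\tilde\ell_0=\ell_0$.
\For{$t=0,\dots,T-1$}
\If{$\tilde\ell_t=\ell_t$ and $\widehat g_t\le\delta$}
\State Set $\chi_t=0$, $\tilde k_t=k_t$ and $\tilde\ell_{t+1}=\ell_{t+1}$.
\Else
\State Choose $a$ minimizing $\widehat S_t(\tilde\ell_t,a)$, or any $a$ if $\tilde\ell_t=\dagger$.
\State Set $\chi_t=1$, $\tilde k_t=c_t(\tilde\ell_t,a)$ and $\tilde\ell_{t+1}=f_t(\tilde\ell_t,a)$.
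\EndIf
\State Set $\zeta_t=\chi_t\1_{\{q_t<D\}}$. The new price at time $t$ is $(1+\eta\zeta_t)q_t$.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Let $\tilde J:=\E_0\sum_t\tilde k_t$. Then
\begin{equation}\label{eq:round}
\E_0\sum_t\chi_tq_t-2T\delta\ \le\ J-\tilde J\ \le\ \E_0\sum_t\chi_tp_t.
\end{equation}
\end{lemma}

\begin{proof}
Consider $\tilde k_t+\E_tH_{t+1}(\tilde\ell_{t+1})-H_t(\tilde\ell_t)$. If $\chi_t=0$, it equals $q_t$. If $\chi_t=1$, it is at most $2\delta$. Indeed, it vanishes if $\tilde\ell_t=\dagger$. Otherwise the chosen action minimizes $S_t(\tilde\ell_t,\cdot)$ up to $2\delta$, and $\min_aS_t(\tilde\ell_t,a)\le H_t(\tilde\ell_t)$. The last inequality holds by \eqref{eq:H} off the reference path, and because $g_t\ge\widehat g_t-\delta>0$ on it. Summing over $t$ gives
\[
\tilde J\le H_0(\ell_0)+\E_0\sum_t(1-\chi_t)q_t+2T\delta=J-\E_0\sum_t\chi_tq_t+2T\delta.
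\]
Next, $\tilde k_t+\E_tV_{t+1}(\tilde\ell_{t+1})-V_t(\tilde\ell_t)$ equals $p_t$ if $\chi_t=0$ and is nonnegative if $\chi_t=1$. Hence
\[
\tilde J\ge V_0(\ell_0)+\E_0\sum_t(1-\chi_t)p_t=J-\E_0\sum_t\chi_tp_t.\qedhere
\]
\end{proof}

A \emph{phase} consists of $R$ consecutive rounds with the same reference path. Each round starts from the price produced by the previous one.

\begin{lemma}\label{lem:phase}
Suppose that the price at the start of a phase satisfies $(1+\eta)^Rq_t\ge D$ for all $t$. If $\bar q$ is the price at its end, then $H[\bar q]$ is a $2\delta$-subsolution.
\end{lemma}

\begin{proof}
Consider the event $g_t[\bar q]>2\delta$. On this event $\bar q_t<D$, by Lemma \ref{lem:H}(2). Prices only increase during a phase. So in every round $q_t<D$ and, by Lemma \ref{lem:H}(2) again, $g_t[q]>2\delta$. Thus $\widehat g_t>\delta$ and $\zeta_t=1$ in all $R$ rounds, which forces $\bar q_t\ge D$. The event is therefore null, and Lemma \ref{lem:H}(1) applies.
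\end{proof}

We draw two conclusions. One phase finds a path that closes a logarithmic fraction of the gap, while several phases determine the gap with a small relative error.

\begin{proposition}[Policy improvement]\label{prop:primal}
Let $\eta=1$ and $R=\lceil\log_2(D/\delta)\rceil$, and run one phase from $q\equiv\delta$. Let $\tilde J^r$ be the cost of the path built in round $r$. Then
\[
\max_{r\le R}\,(J-\tilde J^r)\ge\frac{\Gamma}{R}-5T\delta.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:phase}, $J-\E_0\sum_t\bar q_t=H_0[\bar q](\ell_0)\le V_0(\ell_0)+2T\delta$. Round $r$ raises the price $q^r_t$ by at most $\chi_t^rq_t^r$. Using \eqref{eq:round}, we find
\[
\Gamma-3T\delta\le\E_0\sum_t(\bar q_t-\delta)\le\sum_{r=1}^R\E_0\sum_t\chi^r_tq^r_t\le\sum_{r=1}^R(J-\tilde J^r)+2RT\delta.
\]
Divide by $R$.
\end{proof}

\begin{proposition}[Estimating the gap]\label{prop:dual}
Let $1/\eta$ be an integer, and set
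\[
\Lambda=\lceil\log_{1+\eta}(D/\delta)\rceil,\qquad N=\Lambda/\eta,\qquad R=N+\Lambda.
\]
Starting from $q\equiv\delta$, run $N$ phases, and divide the price by $1+\eta$ after each of them. Let $\bar q^{\,\nu}$ be the price at the end of phase $\nu$, before the division. Then every $H[\bar q^{\,\nu}]$ is a $2\delta$-subsolution, and
\[
\max_{\nu\le N}H_0[\bar q^{\,\nu}](\ell_0)\ge V_0(\ell_0)-3\eta\Gamma-6RT\delta.
\]
\end{proposition}

\begin{proof}
Prices never fall below $\delta(1+\eta)^{-N}$, so Lemma \ref{lem:phase} applies to every phase.

Let $r$ range over all $NR$ rounds. Prices never exceed $(1+\eta)D$, so they are at most $D$ after the last division. The final price at time $t$ is $\delta(1+\eta)^{\sum_r\zeta^r_t-N}$, and therefore
\begin{equation}\label{eq:load}
\sum_r\zeta_t^r\le N+\Lambda.
\end{equation}
By \eqref{eq:round}, $\E_0\sum_t\chi^r_t(q^r_t-p_t)\le2T\delta$. The terms with $q^r_t\ge D$ are nonnegative, since $p_t\le D$. We may thus replace $\chi^r$ by $\zeta^r$. Summing over $r$ and using \eqref{eq:load} gives
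\begin{equation}\label{eq:spent}
\sum_r\E_0\sum_t\zeta^r_tq^r_t\le(N+\Lambda)\Gamma+2NRT\delta.
\end{equation}

The total decrease of the price at time $t$ is at most its initial value plus its total increase:
\[
\frac{\eta}{1+\eta}\sum_{\nu=1}^N\bar q_t^{\,\nu}\le\delta+\eta\sum_r\zeta^r_tq^r_t.
\]
Combining this with \eqref{eq:spent} and $\Lambda=\eta N$, we obtain
\[
\frac1N\sum_{\nu=1}^N\E_0\sum_t\bar q_t^{\,\nu}\le(1+\eta)\Big((1+\eta)\Gamma+2RT\delta+\frac{T\delta}{\Lambda}\Big)\le(1+3\eta)\Gamma+6RT\delta.
\]
The claim follows, because $H_0[q](\ell_0)=V_0(\ell_0)+\Gamma-\E_0\sum_tq_t$.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

The induction on $K$ passes through conservative problems. In this section $\delta=n^{-\alpha}$, where $\alpha$ is a sufficiently large constant. We may assume that $1\le B\le n$.

\subsection{Conservative problems}

\begin{proposition}\label{prop:cons}
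If $(K-1)$-mode problems have a solver of order $p\ge1$, then conservative $K$-mode problems have a solver of order $p+3$.
\end{proposition}

\begin{proof}
Reduce to known costs, with an error of at most $T\delta$. Take as reference path the modes and costs of a strategy that plays a fixed action from the given initial mode. Its gap is at most $D$.

Run the phase of Proposition \ref{prop:primal}. Each path that it builds is generated by a strategy, which copies the action of the reference strategy when $\chi_t=0$. Since the problem is conservative, each of these paths is again a reference path. Estimate their costs $\tilde J^r$ at time $0$ with tolerance $\delta$, and take the path with the smallest estimate as the new reference. Its gap satisfies
\[
\Gamma'\le(1-1/R)\,\Gamma+7T\delta.
\]
After $R^2$ such updates the gap is at most $De^{-R}+7RT\delta\le8RT\delta$. Output an estimate of the final $J$ with tolerance $\delta$. The total error is at most $10RT\delta$. Since $R\le C\alpha\log n$, this is at most $1/n$ for large $\alpha$.

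The construction has $O(R^3)=O(\log^3n)$ layers. Each calls the given solver with $n$ replaced by $n^C$, so $\log w_r\le C\log^pn$. Lemma \ref{lem:layers} completes the proof.
\end{proof}

\subsection{Problems with termination}
A good strategy may now terminate early, and it is then useless as a reference path. We obtain a reference path from an auxiliary conservative problem instead. This path is not near-optimal. However, its cost is of the order of the value for as long as any good strategy survives, and that is enough for Proposition \ref{prop:dual}.

\begin{lemma}\label{lem:halving}
Suppose that the costs are known and nonnegative, and that $V_t(i)\le h$ for all $t$ and $i$, where $h$ is a given constant. Suppose that $c+h\le B$. Let $R$ be as in Proposition \ref{prop:dual} with $\eta=1/768$, and assume that $32RT\delta\le h$. Then one can construct an adapted process $H$, estimates of $H$ with tolerance $\delta$, and known costs $0\le c'\le c+2h$, such that the value $V'$ of the problem with costs $c'$ and transitions $f$ satisfies
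\[
|V'-(V-H)|\le2T\delta\qquad\text{and}\qquad V'\le h/2.
\]
The construction uses one layer that calls a solver for conservative $K$-mode problems, and $O(R^2)$ layers that call at most a solver for $(K-1)$-mode problems.
\end{lemma}

\begin{proof}
The proof is divided into four steps.

\smallbreak\noindent\emph{Step 1 (An auxiliary conservative problem).}
Take $[K]\times A$ as the action set. In mode $i$, the action $(i',a)$ costs
\[
c_t(i',a)+h\1_{\{i'\ne i\}}
\]
and leads to $f_t(i',a)$, with $\dagger$ replaced by the mode $1$. Thus the controller may jump to any mode for the fee $h$, and is restarted instead of terminated.

Attach estimates of the values of this problem, and from them estimates of its $Q$-values with tolerance $\delta$. For each starting point $(s,j)$ with $s<T$ and $j\in[K]$, attach the modes and costs $(\ell_t,k_t)_{t\ge s}$ of the strategy that starts at $\ell_s=j$ and minimizes the estimated $Q$-values. By \eqref{eq:regret}, it is optimal for the auxiliary problem up to $2T\delta\le h$.

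In Steps 2 and 3 we fix $(s,j)$. The at most $KT$ starting points are treated side by side in the same layers.

\smallbreak\noindent\emph{Step 2 (Truncation).}
Let $\theta$ be the first $t\ge s$ with $k_s+\dots+k_t>32h$, and let $\theta=T$ if there is none. This is a stopping time, since the costs are known. Set
\[
c_t^\theta=c_t\1_{\{t<\theta\}},\qquad k_t^\theta=k_t\1_{\{t<\theta\}}.
\]
Let $V^\theta$ be the value of the original problem with costs $c^\theta$. Clearly $0\le V^\theta\le V\le h$. We claim that
\begin{equation}\label{eq:trunc}
V^\theta_s(j)\ge V_s(j)-h/8.
\end{equation}

Consider the strategy from $(s,j)$ that is optimal for $c^\theta$ before $\theta$ and optimal for $c$ from $\theta$ on. Let $\tau$ be the first time at which its mode $i_t$ is $\dagger$, with $\tau=T$ if there is none. Its expected cost under $c$ is
\begin{equation}\label{eq:concat}
V_s^\theta(j)+\E_sV_\theta(i_\theta)\le V_s^\theta(j)+h\,\P(\theta<\tau\,|\,\cF_s)\le2h.
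\end{equation}

In the auxiliary problem, play this strategy without jumps before $\tau$, and copy the actions of the path $(\ell,k)$ from $\tau$ on. If $\tau<T$, the cost at time $\tau$ is at most $k_\tau+h$, and afterwards the two paths coincide. The expected total cost is therefore at most $3h+\E_s\sum_{t\ge\tau}k_t$. Since $(\ell,k)$ is $h$-optimal, we deduce that
\[
\E_s\sum_{s\le t<\tau}k_t\le4h.
\]
The $k_t$ are nonnegative, so this sum exceeds $32h$ on $\{\theta<\tau\}$. Markov's inequality gives $\P(\theta<\tau\,|\,\cF_s)\le1/8$. The left side of \eqref{eq:concat} is at least $V_s(j)$, and \eqref{eq:trunc} follows.

\smallbreak\noindent\emph{Step 3 (Pricing).}
We check that $(\ell,k^\theta)$ is a reference path for the costs $c^\theta$. For $t\ge\theta$, all terms in \eqref{eq:slack} vanish. For $t<\theta$, let $(i',a)$ be the action of the path. Since $0\le V^\theta\le h$ and $V^\theta(\dagger)=0$,
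\[
V_t^\theta(\ell_t)\le h\1_{\{i'\ne\ell_t\}}+V_t^\theta(i')\le k_t+\E_tV^\theta_{t+1}(f_t(i',a))\le k_t+\E_tV_{t+1}^\theta(\ell_{t+1}),
\]
which is \eqref{eq:slack}. The gap of this path is at most $\E_s\sum_{t\ge s}k^\theta_t\le32h$.

Apply Proposition \ref{prop:dual} from time $s$, and note that $3\eta\cdot32h=h/8$. We obtain processes $H^{s,j,\nu}$, $\nu\le N$, defined for $t\ge s$. They are $2\delta$-subsolutions for $c^\theta$, and hence also for $c\ge c^\theta$. By \eqref{eq:trunc},
\begin{equation}\label{eq:root}
\max_{\nu\le N}H_s^{s,j,\nu}(j)\ge V_s(j)-h/4-6RT\delta.
\end{equation}

\smallbreak\noindent\emph{Step 4 (New costs).}
Define
\[
H_t(i):=\max\Big\{0,\ \max_{s\le t,\ j\in[K],\ \nu\le N}H_t^{s,j,\nu}(i)\Big\}.
\]
The zero process is a subsolution, because $c\ge0$. Every process in the maximum at time $t$ also appears in the maximum at time $t+1$. Hence $H$ is a $2\delta$-subsolution. Together with \eqref{eq:root}, this gives
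\begin{equation}\label{eq:sandwich}
-2T\delta\le V-H\le h/4+6RT\delta.
\end{equation}

By Lemma \ref{lem:H}(3), applied with tolerance $\delta/3$, and one further layer, we can estimate with tolerance $\delta$ both $H$ and
\[
\bar c_t(i,a):=c_t(i,a)+\E_tH_{t+1}(f_t(i,a))-H_t(i)\ge-2\delta.
\]
Let $c'$ be the positive part of the estimate of $\bar c$. Then $|c'-\bar c|\le2\delta$. Since $0\le H\le h+2T\delta$, we also have $c'\le c+2h$. By \eqref{eq:bellman}, the problem with costs $\bar c$ has value $V-H$. Therefore $|V'-(V-H)|\le2T\delta$, and \eqref{eq:sandwich} gives $V'\le h/4+8RT\delta\le h/2$.

The conservative solver is used only in Step 1, and Step 3 has $NR\le R^2$ rounds.
\end{proof}

\begin{proposition}\label{prop:general}
If $(K-1)$-mode problems have a solver of order $p\ge1$, then $K$-mode problems have a solver of order $p+4$.
\end{proposition}

\begin{proof}
For $i\in[K]$, add the amount
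\[
B+(T-t-1)B\,\1_{\{f_t(i,a)=\dagger\}}
\]
to $c_t(i,a)$. Every path that is alive at time $t$ pays exactly $(T-t)B$ more from then on. The values are thus shifted by $(T-t)B$ and lie in $[0,2TB]$, while the costs lie in $[0,2TB]$. Replace the costs by the positive parts of their estimated conditional means, with an error of at most $T\delta$ in the values. Costs and values now lie in $[0,h_0]$, where $h_0=3n^2$.

Apply Lemma \ref{lem:halving} successively with $h=h_0,h_0/2,h_0/4,\dots$, as long as $h\ge1/(2n)$. There are $m=O(\log n)$ applications. The costs remain below $5h_0$, so $6h_0$ can serve as the bound $B$ in all of them. Hence $R\le C\alpha\log n$, and the condition $32RT\delta\le h$ holds throughout if $\alpha$ is large.

The value of the last problem lies in $[0,1/(2n)]$. Output the sum of the $m$ estimates of $H_0(i)$, minus the initial shift. The error is at most
\[
\frac1{2n}+T\delta+m(2T+1)\delta\le\frac1n.
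\]
There are $O(\log n)$ layers that call the conservative solver, which has order $p+3$ by Proposition \ref{prop:cons}. The other $O(\log^3n)$ layers call at most a solver of order $p$. Lemma \ref{lem:layers} gives a solver of order $p+4$.
\end{proof}

\subsection{Conclusion}
For $K=0$ there is nothing to compute, so we may start the induction with $p=1$. Proposition \ref{prop:general} then gives a solver of order $4K+1$ for every $K$. This is the first claim of Theorem \ref{thm:upper}.

For the second claim, two layers estimate $Q_t(x,i,a)$: one attaches estimates of $V$, and the other takes the expectation in \eqref{eq:bellman}. By taking medians, we can estimate all the $Q_t(X_t,i_t,a)$, $a\in A$, within $\varepsilon/(4T)$, with total failure probability at most $\varepsilon/(4T^2B)$. Play an action with the smallest estimate. Since $Q_t-V_t\le2TB$, each term on the right side of \eqref{eq:regret} has expectation at most
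\[
\frac{\varepsilon}{2T}+2TB\cdot\frac{\varepsilon}{4T^2B}=\frac\varepsilon T.
\]
The strategy is therefore $\varepsilon$-optimal. Its cost per decision satisfies \eqref{eq:bound} after enlarging $C_K$. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $m$ be the largest power of two with $m\le K$, so that $m-1\ge(K-1)/2$. Let $\mathbb F$ be the field with $m$ elements, and let $T'$ be the exponent in the statement. The claim is trivial if $T'=0$. Otherwise we construct problems with horizon $T'$ whose modes and actions are the elements of $\mathbb F$. Unused modes, duplicate actions and periods without cost bring them to the required size.

\smallbreak\noindent\emph{Step 1 (The problems).}
Let $E$ be the tree of words over $\mathbb F$ of length at most $T'$, with root $\emptyset$. A \emph{labelling} is a map $z:E\to\mathbb F$ such that
\[
z(xr)=z(x0)+r\,z(x)\qquad\text{for all }r\in\mathbb F\text{ and all words }x\text{ of length less than }T'.
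\]
The labellings form a vector space. Each of them defines a conservative problem. From the word $x$, draw $r$ uniformly in $\mathbb F$, move to $xr$, and set $f(i,a)=a+ri$. The only cost is paid in the last period, and equals $\1_{\{a+ri\ne z(xr)\}}$.

If $i=z(x)$, the action $a=z(x0)$ keeps the mode equal to the label. If $i\ne z(x)$, then for every $a$ the affine map $r\mapsto a+ri-z(xr)$ has nonzero slope, and so has exactly one zero. It follows that
\[
V_0(\emptyset,0)=(1-1/m)^{T'}\,\1_{\{z(\emptyset)\ne0\}}.
\]
Moreover, $(1-1/m)^{T'}\ge e^{-T'/(m-1)}\ge3\varepsilon$. An estimate within $\varepsilon$ thus reveals whether $z(\emptyset)=0$. On the other hand, the result of a simulator call depends on $z$ through the label of at most one leaf.

\smallbreak\noindent\emph{Step 2 (Few leaves do not determine the root).}
We claim that for every set $\mathcal S$ of fewer than $2^{T'}$ leaves there is a labelling $z^{\mathcal S}$ that equals $1$ at the root and vanishes on $\mathcal S$.

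We argue by induction on the depth, the case of depth $0$ being clear. At most one child of the root has $2^{T'-1}$ or more leaves of $\mathcal S$ below it. Call it $r_0$, choosing $r_0$ arbitrarily if there is no such child. Label the subtree of $r_0$ by zero. Label the subtree of each $r\ne r_0$ by $r-r_0$ times the labelling given by the induction hypothesis. The child $r$ then has label $r-r_0$, which is compatible with the label $1$ at the root.

\smallbreak\noindent\emph{Step 3 (Indistinguishability).}
Suppose that the algorithm always makes fewer than $2^{T'}$ calls. Fix its internal randomness and the draws of the simulator. Any possible course of the computation occurs exactly when $z$ takes prescribed values on some set $\mathcal S$ of fewer than $2^{T'}$ leaves. The map $z\mapsto z+z^{\mathcal S}$ preserves these values, and it is a bijection from $\{z(\emptyset)=0\}$ onto $\{z(\emptyset)=1\}$. The output therefore has the same law whether $z$ is uniform on the first set or on the second. It cannot be correct with probability $3/4$ in both cases. \qed

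\appendix
\section{Proof of Theorem \ref{thm:diffusion}}\label{app}

Here constants depend only on $K$, $L$ and $\rho$. Fix a step $\Delta\le1$ and a horizon $T\Delta$. Let $(\bar X_k)$ be the Euler scheme driven by $W$, and set
\[
\omega:=\max_{k\le T}\ \sup\big\{|X_t-\bar X_k|:\ t\ge0,\ |t-k\Delta|\le\Delta\big\}.
\]
The standard strong estimates (see \cite[Sections 4.5 and 10.2]{KP}) give
\[
\E\max_{k\le T}|X_{k\Delta}-\bar X_k|^2\le CM^2e^{CT\Delta}\Delta,\qquad\E\sup_{k\Delta\le t\le(k+1)\Delta}|X_t-X_{k\Delta}|^4\le CM^4e^{CT\Delta}\Delta^2
\]
for $k\le T$. Their proofs use only Gr\"onwall's lemma and the Burkholder--Davis--Gundy inequality, whose constants do not depend on $d$. Summing the second bound over $k$, we obtain $\E\,\omega\le CMe^{CT\Delta}\Delta^{1/4}$.

Consider the following $K$-mode problem over $\bar X$, written in terms of rewards. At step $k<T$, in mode $i$, the controller may stop and receive $e^{-\rho k\Delta}G(\bar X_k)$. Alternatively, she may move to any mode $j$ and receive $e^{-\rho k\Delta}(\Delta\pi_j(\bar X_k)-\kappa(i,j))$. Let $\bar U$ be the value, and set
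\[
\beta:=CM\big(\E\,\omega+\Delta+e^{-\rho T\Delta}\big).
\]
A discrete strategy defines a control in \eqref{eq:switching} that acts only at grid times before $T\Delta$. Their expected rewards differ by at most $\beta$. In particular, $\bar U\le U+\beta$.

Conversely, take a control $(I,\tau)$ and let $k^*=\lceil\tau/\Delta\rceil$. Define a discrete strategy that stops at step $k^*$ if $k^*<T$. If $k^*>0$, it keeps the initial mode at step $0$. At step $1\le k<\min\{k^*,T\}$, it chooses the mode $j$ that maximizes $\pi_j(\bar X_k)$ among the values of $I$ on $[(k-1)\Delta,k\Delta)$.

This strategy is adapted. Its modes form a subsequence of those of $I$, and each of its switches occurs no earlier than the switches it replaces. By the triangle inequality, its discounted switching costs do not exceed those of $I$. Its running reward at step $k\ge1$ is at least
\[
\int_{(k-1)\Delta}^{k\Delta}e^{-\rho t}\pi_{I_t}(X_t)\,\dd t-CMe^{-\rho k\Delta}\Delta(\omega+\Delta).
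\]
Step $0$, the last interval before $\tau$, the stopping reward and the truncation at $T\Delta$ together cause a loss of at most $CM(\omega+\Delta+e^{-\rho T\Delta})$. Hence $U\le\bar U+\beta$.

Choose the horizon $T\Delta$ of order $\rho^{-1}\log(CM/\varepsilon)$, and then $\Delta=(\varepsilon/M)^C$, so that $\beta\le\varepsilon/4$. The discrete problem has $K+1$ actions, rewards bounded by $2M$, and $T\le(M/\varepsilon)^C$ periods. One simulator call costs $O(d^2)$. Theorem \ref{thm:upper}, applied with accuracy $\varepsilon/2$, gives both assertions. \qed

\end{document}
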